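\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\bt}{\mathbf{t}}

\title{Convergence and Quantum Modularity in Quantum $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the genus-zero quantum $K$-theory of every smooth complex projective variety converges. The $J$-function is holomorphic both inside and outside the unit circle in the loop variable $q$. We then prove that the fundamental solution of the small theory, divided by the $q$-Gamma class, is a holomorphic quantum modular form: near the large radius limit, its $SL_2(\mathbb{Z})$-cocycle continues analytically across the real axis. No mirror or integral representation is assumed.
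\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Quantum $K$-theory, due to Givental and Lee \cite{Gi1,Lee}, studies holomorphic Euler characteristics on moduli spaces of stable maps. Its generating functions are formal power series in the Novikov variables. Their coefficients are rational functions of a variable $q$, with poles at roots of unity. In this paper we answer two analytic questions about these series, for an arbitrary smooth projective target.

The first question is whether they converge. The small quantum $K$-product of a flag variety is polynomial \cite{ACT}. Iritani, Milanov and Tonita \cite{IMT} proved convergence of the big product for certain targets, including projective spaces and the flag manifold $\mathrm{Fl}_3$, by reconstructing it from a $q$-difference equation. To our knowledge, the general case has remained open. Two features of $K$-theory make it harder than its cohomological counterpart. There is no dimension constraint on the invariants, and the poles in $q$ become dense in the unit circle as the degree grows.

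The second question is whether the resulting functions of $q=e^{2\pi i\tau}$ have a modular property. For toric targets they are $q$-hypergeometric series \cite{Gi4}, which appear in physics as holomorphic blocks of three-dimensional gauge theories \cite{JM}. Pasquetti \cite{Pa} and Beem--Dimofte--Pasquetti \cite{BDP} observed that the blocks at $\tau$ and at $-1/\tau$ combine into the partition function of a squashed three-sphere, which is still defined for $\tau>0$. In Zagier's terminology, the matrix of blocks is a \emph{holomorphic quantum modular form}: it is not modular, but its failure to be modular is analytic on a larger domain than the matrix itself (see \cite{GZ}). Garoufalidis and Wheeler \cite{GW} formulated this as a property of $q$-difference equations. They proved it for the generalized $q$-hypergeometric equation and for several equations from complex Chern--Simons theory.

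These results come from explicit integrals of Faddeev's quantum dilogarithm. For a general variety no such integral is known. We show that the modular property holds nevertheless, and that it is a consequence of the behavior of quantum $K$-theory at roots of unity.

\subsection{Convergence theorem and modularity theorem}
Let $X$ be a smooth complex projective variety. We use the Chern character to identify $K^0_{\mathrm{top}}(X)\otimes\C$ with $H:=H^{\mathrm{even}}(X,\C)$. For $\lambda\in\C^*$, let $\Psi^\lambda$ be the automorphism of $H$ which acts on $H^{2k}$ by $\lambda^k$. For integral $\lambda$ it is an Adams operation. Fix integral ample classes $p_1,\dots,p_r$ which form a basis of $\mathrm{NS}(X)\otimes\mathbb{Q}$. Curve classes are taken up to numerical equivalence, and we set
\[
Q^\beta:=\prod_jQ_j^{p_j\cdot\beta},\qquad|\beta|:=\sum_jp_j\cdot\beta.
\]

Let $\{\phi_a\}$ be a homogeneous basis of $H$, and let $\{\phi^a\}$ be the dual basis for the pairing $\chi(u\otimes v)$. Fix finitely many Laurent polynomials $\Phi_i\in H[q,q^{-1}]$, among them the $\phi_a$, and put $\bt=\sum_it^i\Phi_i$. The $K$-theoretic $J$-function is
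\[
\cJ(\bt):=1-q+\bt(q)+\sum_{a,n,\beta}\frac{Q^\beta}{n!}\,\phi^a\Big\langle\frac{\phi_a}{1-qL},\bt(L),\dots,\bt(L)\Big\rangle^K_{0,n+1,\beta}.
\]
Here $L$ stands for the cotangent line bundles, and the bracket is the virtual Euler characteristic on $\Mbar_{0,n+1}(X,\beta)$. For $\delta>0$, define
\[
\mathcal{A}_\delta:=\{q\in\C:\ |q-\zeta|\geq\delta m^{-3}\text{ for all $m$ and all roots of unity $\zeta$ of order $m$}\}.
\]
The union of these sets contains every $q$ with $|q|\neq1$ and almost every point of the unit circle.

\begin{theorem}\label{thmA}
There is a constant $C$ such that
\[
\big|\langle\Phi_{i_1}(L),\dots,\Phi_{i_n}(L)\rangle^K_{0,n,\beta}\big|\leq C^{n+|\beta|}\,n!
\]
for all $n\geq1$ and all $\beta$. In particular, the big quantum $K$-product converges near $t=Q=0$. Moreover, there is a polydisc $\mathbb{D}$ around $t=Q=0$ such that the series $\cJ(\bt)-(1-q+\bt)$ converges uniformly on $\mathbb{D}\times\mathcal{A}_\delta$ for every $\delta>0$.
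\end{theorem}

To state the second theorem, consider the fundamental solution of the small theory,
\[
S(q,Q)\phi:=\phi+\sum_{a,\ \beta\neq0}Q^\beta\phi^a\Big\langle\frac{\phi_a}{1-qL},\phi\Big\rangle^K_{0,2,\beta},
\]
and the $q$-Gamma class
\[
\Gamma(q):=\prod_{x}\prod_{l\geq1}\frac{1-q^l}{1-e^{-x}q^l}\in H,\qquad|q|<1,
\]
where $x$ runs over the Chern roots of $T_X$. Elements of $H$ act on $H$ by cup product. Let $s=\sum_js_jp_j$, and write $Q=e^s$ for $Q_j=e^{s_j}$. For $\tau$ in the upper half-plane and small $Q$, we define
\[
U(s,\tau):=\Gamma(e^{2\pi i\tau})^{-1}\,S(e^{2\pi i\tau},e^s)\in GL(H).
\]
For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb{Z})$, the failure of $U$ to transform like a Jacobi form is measured by
\begin{equation}\label{eq:cocycle}
\Omega_\gamma(s,\tau):=U\Big(\frac{s}{c\tau+d},\frac{a\tau+b}{c\tau+d}\Big)^{-1}\,\Psi^{c\tau+d}\,\exp\Big(\frac{-cs}{2\pi i(c\tau+d)}\Big)\,U(s,\tau).
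\end{equation}

\begin{theorem}\label{thmB}
Let $\gamma\in SL_2(\mathbb{Z})$, and let $\tau_0$ be a real number with $c\tau_0+d>0$. There is a constant $T$ such that $\Omega_\gamma$ extends to a holomorphic $GL(H)$-valued function in a neighborhood of every point $(s,\tau_0)$ with $\operatorname{Re}s_j<-T$ for all $j$.
\end{theorem}

For $\gamma\tau=-1/\tau$, we also identify the continuation in the lower half-plane. It is given by (\ref{eq:Omega}) in terms of the values of $S$ at $|q|>1$. Thus a single analytic function links quantum $K$-theory inside and outside the unit circle.

\begin{remark}
Both theorems concern genus zero, and both are local near $Q=0$. We make no claim about global continuation in the Novikov variables.
\end{remark}

Our main tool is the adelic characterization of Givental and Tonita \cite{GT}. It describes the singularity of $\cJ$ at a root of unity of order $m$ in terms of quantum cohomology with Novikov variable $Q^m$. The contribution of that root is therefore exponentially small in $m$, which compensates for the density of the poles. At $\tau=k/m$, the two factors $U$ in (\ref{eq:cocycle}) for $\gamma\tau=-1/\tau$ are singular at roots of unity of orders $m$ and $k$. Since $(e^s)^m=(e^{s/\tau})^k$, the two singularities come from the same point of quantum cohomology, and they cancel.

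\subsection{Plan of the paper}
Section \ref{sec:coh} contains the estimates that we need in quantum cohomology. In Section \ref{sec:adelic}, we recall the adelic characterization. We prove Theorem \ref{thmA} in Section \ref{sec:conv} and Theorem \ref{thmB} in Section \ref{sec:mod}.

\begin{convention}
The letter $C$ denotes a constant which depends only on $X$ and on fixed auxiliary choices. Its value may change from line to line. We give $H$ the $\ell^1$-norm in the basis $\{\phi_a\}$. The norm of a polynomial in the parameters is the sum of the norms of its coefficients.
\end{convention}

\section{Estimates in quantum cohomology}\label{sec:coh}
In this section, we first bound the genus-zero Gromov--Witten invariants of $X$. Then we estimate the fundamental solution of the quantum connection. For earlier convergence results, see \cite{Ir,Zi,CI}. We need the bound for every $X$, so we include a proof. It starts from Siebert's formula for the virtual class \cite{Si}, which McLean \cite{McL} has also used to bound Gromov--Witten invariants.

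\subsection{Some bundles on spaces of stable maps}
Fix an embedding $X\subsetneq\PP^N$ with $N\geq2$. For $d\geq1$, let $A=\Mbar_{0,n}(\PP^N,d)$. This is a smooth, proper, irreducible Deligne--Mumford stack. Let $\pi$ be its universal curve and $f$ the universal map. For $k\geq1$, define the vector bundle
\[
\cE_k:=\pi_*(\omega_\pi\otimes f^*\cO(k))=\big(R^1\pi_*f^*\cO(-k)\big)^\vee
\]
of rank $kd-1$. We put $h=\sum_i\mathrm{ev}_i^*c_1(\cO(1))$, and we write $\mathrm{s}(V):=c(V^\vee)^{-1}$ for a vector bundle $V$. If $V$ is globally generated, then the components of $c(V)$ and $\mathrm{s}(V)$ take effective cycles to effective cycles \cite[Example 12.1.7]{Fu}.

\begin{lemma}\label{lem:gg}
Given finitely many $k\geq1$, there is a generically finite surjection $A'\to A$ from an integral projective variety on which these $\cE_k$ become globally generated.
\end{lemma}
\begin{proof}
Let $F$ be a form of degree $k$. Let $A_F\subset A$ be the open locus where $f^*F$ vanishes transversally at $kd$ smooth points. By Bertini's theorem, finitely many $A_F$ cover $A$. Choose $A'$ so that, for each of these $F$, the zeros of $f^*F$ on the generic curve extend to sections $x_1,\dots,x_{kd}$ of the universal curve over $A'$.

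The derived pushforward of the complex $[f^*\cO(-k)\xrightarrow{F}\cO]$, placed in degrees $-1$ and $0$, is a vector bundle $\mathcal{B}$. It sits in an exact sequence
\[
0\to\cO\to\mathcal{B}\to\cE_k^\vee\to0.
\]
Restriction to $x_i$ gives a map $\epsilon_i:\mathcal{B}\to\cO$ which is the identity on $\cO$. Hence the differences $\epsilon_i-\epsilon_j$ are global sections of $\cE_k$. Over $A_F$ the zero scheme of $f^*F$ is finite \'etale, so it is the disjoint union of the $x_i$. Therefore these sections generate $\cE_k$ over $A_F$.
\end{proof}

\begin{lemma}\label{lem:loc}
For fixed $k_1,\dots,k_b\geq1$, we have
\[
\int_Ae^h\prod_{j=1}^bc(\cE_{k_j})\,\mathrm{s}(\cE_{k_j})\leq C^{n+d}\,n!.
\]
\end{lemma}
\begin{proof}
We apply Kontsevich's localization formula \cite{Ko} to the component of the integrand of degree $\dim A$. The result does not depend on the torus weights $\lambda_0,\dots,\lambda_N$, and we take them to be the $(N+1)$-st roots of unity. On a fixed locus, the equivariant Chern roots of $\cE_k$ are pure weights of absolute value at most $k$. Since $\dim A\leq C(n+d)$, the integrand restricts to a number of absolute value at most $C^{n+d}$.

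The fixed loci are indexed by decorated trees $G$. The contribution of $G$ is this number, divided by $|\mathrm{Aut}\,G|$, times the following factors. An edge of degree $e$ joining the fixed points $i$ and $j$ contributes
\[
\frac{(-1)^ee^{2e-1}}{(e!)^2(\lambda_i-\lambda_j)^{2e}}\prod_{l\neq i,j}\prod_{a=0}^e\Big(\frac{a\lambda_i+(e-a)\lambda_j}{e}-\lambda_l\Big)^{-1}.
\]
Its absolute value is at most $C^e$, because the weights are in strictly convex position. A vertex $v$ over the fixed point $i$,  with $k_v$ edges and markings in total, contributes
\[
\prod_{l\neq i}(\lambda_i-\lambda_l)^{\mathrm{val}(v)-1}\cdot\prod w^{-1}\cdot\Big(\sum w^{-1}\Big)^{k_v-3}.
\]
Here $w=(\lambda_i-\lambda_j)/e$ runs over the tangent weights of the edges at $v$. Let $d_v$ be the sum of their degrees. Since $\operatorname{Re}(\lambda_i/w)=e/2$, we have $d_v/2\leq|\sum w^{-1}|\leq Cd_v$. Using $d_v^{k_v-1}\leq\exp(d_v)(k_v-1)!$, we bound the vertex factor by $C^{d_v+k_v}(k_v-1)!$.

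Finally, $\prod_v(k_v-1)!/|\mathrm{Aut}\,G|$ is at most the number of isomorphism classes of planar structures on $G$. There are at most $C^{n+d}n!$ planar decorated trees of degree $d$ with $n$ labeled legs.
\end{proof}

\subsection{Bounding the virtual class}
Brackets without a superscript denote cohomological Gromov--Witten invariants.

\begin{proposition}\label{prop:coh}
We have $|\langle\phi_{a_1},\dots,\phi_{a_n}\rangle_{0,n,\beta}|\leq C^{n+|\beta|}n!$.
\end{proposition}
\begin{proof}
We may assume that $\beta$ has degree $d\geq1$ in $\PP^N$. Note that $d\leq C|\beta|$. Let $M=\Mbar_{0,n}(X,\beta)\subset A$, and let $\mathcal{N}$ be the normal bundle of $X$. The virtual tangent bundle of $M$ is $T_A-R\pi_*f^*\mathcal{N}$. So Siebert's formula \cite{Si} reads
\begin{equation}\label{eq:siebert}
[M]^\vir=\big\{c(R\pi_*f^*\mathcal{N})\cap\mathrm{s}(M,A)\big\}_{\mathrm{vdim}},
\end{equation}
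where $\mathrm{s}(M,A)$ is the Segre class. We express both factors through globally generated bundles.

Suppose that $X$ is cut out by $r_1$ forms of degree $k_1$. Multiplication by the forms $X_idX_j-X_jdX_i$ defines a map
\[
\pi_*f^*\cO(k_1)\to\cE_{k_1+2}^{\oplus\binom{N+1}2}.
\]
It is injective on every fiber. Indeed, a section in its kernel vanishes on all non-contracted components of the curve, and hence everywhere. Thus $M$ is open and closed in the zero scheme of a section of a bundle $\cE$, which is the sum of a fixed number of copies of $\cE_{k_1+2}$.

Next, choose exact sequences of vector bundles on $X$
\[
0\to K_1\to\cO(-k_1)^{r_1}\to\mathcal{N}^\vee\to0,\qquad0\to K_2\to\cO(-k_2)^{r_2}\to K_1\to0.
\]
Take $k_0$ such that $V(k_0-1)$ is globally generated for each bundle $V$ in these sequences. For $k\geq k_0$, the functor $V\mapsto\pi_*(\omega_\pi\otimes f^*V(k))$ takes them to exact sequences of vector bundles on $M$. We obtain
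\begin{equation}\label{eq:GH}
0\to\mathcal{G}'_k\to\cE_{k-k_1}^{\oplus r_1}\to\mathcal{G}_k\to0,\qquad\mathcal{G}_k=\big(R^1\pi_*f^*\mathcal{N}(-k)\big)^\vee,
\end{equation}
where $\mathcal{G}_k'$ is a quotient of $\cE_{k-k_2}^{\oplus r_2}$. Since $(1-\cO(-1))^{N+1}=0$ in $K$-theory, there are fixed integers $a_k$ with $\mathcal{N}=\sum_{k=k_0}^{k_0+N}a_k\mathcal{N}(-k)$. Hence
\[
c(R\pi_*f^*\mathcal{N})=\prod_kc(\mathcal{G}_k^\vee)^{-a_k}.
\]

Apply Lemma \ref{lem:gg} to the finitely many $\cE_k$ that have appeared. After blowing up $A'$, we may assume that the preimage of the above zero scheme is a Cartier divisor $D$. Then $\cO(D)$ is a subbundle of $\cE$, and the quotient $\mathcal{Q}$ is globally generated. Let $D_\beta$ be the part of $D$ over $M$, and let $\kappa$ be the degree of $A'\to A$. Then $\kappa\,\mathrm{s}(M,A)$ is the pushforward of
\[
(1+D)^{-1}\cap[D_\beta]=c(\cE)^{-1}c(\mathcal{Q})\cap[D_\beta].
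\]
So (\ref{eq:siebert}) writes $\kappa[M]^\vir$ as a signed sum of effective cycles. Each of them is a product of Chern and Segre classes of the globally generated bundles $\mathcal{G}_k$, $\cE$ and $\mathcal{Q}$, applied to $[D_\beta]$.

Represent the $\phi_a$ by fixed differential forms. The exterior product of $n$ of them has pointwise norm at most $C^n$ on $X^n$. By Wirtinger's formula for the volume, every effective cycle $\xi$ on $M$ satisfies
\[
\Big|\int_\xi\prod_i\mathrm{ev}_i^*\phi_{a_i}\Big|\leq C^n\int_\xi e^h.
\]
We apply this to each cycle above. By (\ref{eq:GH}) and the global generation of $\mathcal{G}'_k$, the resulting numbers can only increase when $\mathcal{G}_k$ is replaced with $\cE_{k-k_1}^{\oplus r_1}$. Therefore
\[
|\langle\phi_{a_1},\dots,\phi_{a_n}\rangle_{0,n,\beta}|\leq\frac{C^n}\kappa\int_{A'}\Theta\cdot c(\mathcal{Q})\cdot D,
\]
where $\Theta$ is a fixed product of the type in Lemma \ref{lem:loc}. Now $c(\mathcal{Q})\cdot D=c(\cE)-c(\mathcal{Q})$ and $\int_{A'}\Theta\,c(\mathcal{Q})\geq0$. So the right side is at most $C^n\int_A\Theta\,c(\cE)$, and Lemma \ref{lem:loc} finishes the proof.
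\end{proof}

\subsection{The fundamental solution}
For $\theta=\sum\theta^a\phi_a$, define $Y(\theta,Q,z)$ in terms of the Poincar\'e pairing by
\[
(Yu,v)=(u,v)+\sum_{n,\beta}\frac{Q^\beta}{n!}\Big\langle\frac v{z-\psi},u,\theta,\dots,\theta\Big\rangle_{0,n+2,\beta}.
\]
We recall its standard properties (see \cite{Gi2,CG1}). We have $Y|_{Q=0}=e^{\theta/z}$, and $Y(z)^{-1}$ is the adjoint of $Y(-z)$. If $*$ denotes the quantum product, then
\begin{equation}\label{eq:qde}
z\partial_{\theta^a}Y=Y\circ(\phi_a*),\qquad zQ_j\partial_{Q_j}Y=Y\circ(p_j*)-p_jY.
\end{equation}
The dimension axiom gives
\begin{equation}\label{eq:homog}
\Psi^\lambda\,Y(\theta,Q,\lambda z)\,\Psi^{1/\lambda}=Y(\lambda^{-1}\Psi^\lambda\theta,\lambda^{-c_1}Q,z),
\end{equation}
where $c_1=c_1(T_X)$, and $\lambda^{-c_1}Q$ means that $Q^\beta$ is multiplied by $\lambda^{-c_1\cdot\beta}$.

Fix a class $\theta_0\in H^{\geq4}$, to be specified in (\ref{eq:theta0}). Define
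\[
\widehat Y(\sigma,Q,z):=e^{-\theta_0/z}\,Y(\theta_0+\sigma,Q,z),\qquad\widehat Y^{\pm1}=\sum_{n,k\geq0}Y^\pm_{n,k}(\sigma,Q)\,z^{-k},
\]
where $Y^\pm_{n,k}$ is a homogeneous polynomial of degree $n$ in the coordinates $\sigma^a$, $Q_j$. Note that $\widehat Y|_{Q=0}=e^{\sigma/z}$.

\begin{lemma}\label{lem:Y}
There is an integer $\nu$ such that $Y^\pm_{n,k}=0$ for $k>\nu n$. Moreover, $\|Y^\pm_{n,k}\|\leq C^n/k!$.
\end{lemma}
\begin{proof}
By the dimension axiom, a nonzero invariant of degree $\beta$ with $n$ other insertions has at most $C(n+|\beta|+1)$ insertions of $\theta_0$. Hence $\widehat Y$ is well defined. By Proposition \ref{prop:coh}, the quantum product at $\theta_0+\sigma$ converges for small $(\sigma,Q)$.

Let $p=\sum p_j$, and write $(\sigma+p)*=p+\sum_{j\geq1}B_j$, where $B_j$ is homogeneous of degree $j$ and $\|B_j\|\leq C^j$. By (\ref{eq:qde}), the part $Y_n$ of $\widehat Y$ of degree $n$ satisfies
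\[
(nz+\mathrm{ad}_p)Y_n=\sum_{j=1}^nY_{n-j}B_j.
\]
Choose $\nu$ with $\mathrm{ad}_p^\nu=0$. Then $(nz+\mathrm{ad}_p)^{-1}$ is a polynomial of degree at most $\nu$ in $1/z$, of norm at most $C(1+1/(n|z|))^\nu$. By induction, $Y_n$ has degree at most $\nu n$ in $1/z$, and
\[
\|Y_n(z)\|\leq C^n\prod_{i=1}^n\Big(1+\frac1{i|z|}\Big)^\nu.
\]
For $|z|=1/k$ and $1\leq k\leq\nu n$, the product equals $\binom{n+k}n^\nu\leq C^n$. Cauchy's estimate gives $\|Y^+_{n,k}\|\leq C^nk^{-k}$. The statement for $\widehat Y^{-1}$ follows by taking adjoints.
\end{proof}

\section{The adelic characterization}\label{sec:adelic}
In this section, we introduce the classical factors attached to roots of unity. Then we state the theorem of Givental and Tonita. Throughout, $\zeta$ is a root of unity of order $m$, and $z$ is the local coordinate at $\zeta$ defined by
\[
q=\zeta e^{-z/m}.
\]
We write $F_\zeta$ for the Laurent expansion in $z$ of a rational function $F(q)$.

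\subsection{Euler--Maclaurin asymptotics}
Given $u\in\C[[x,z]]$, the equation $v(x+z,z)-v(x,z)=u$ has a unique solution $v\in z^{-1}x\,\C[[x,z]]$. In terms of the Bernoulli numbers $b_i$, it is
\begin{equation}\label{eq:EM}
v=\frac1z\int_0^x\sum_{i\geq0}\frac{b_i}{i!}(z\partial_x)^iu\,dx.
\end{equation}

\begin{definition}\label{def:box}
Let
\[
g_\zeta(x,z):=\frac{\prod_{l=1}^m(1-e^{-x}q^l)}{m(x+z)}.
\]
This is a power series with constant term $1$. We define $\Box_\zeta(x,z)$ to be the unique element of $\exp(z^{-1}x\,\C[[x,z]])$ such that
\[
\Box_\zeta(x+z,z)=g_\zeta(x,z)\,\Box_\zeta(x,z).
\]
We denote by $\Box_\zeta(z)\in H((z))$ its product over the Chern roots $x$ of $T_X$.
\end{definition}

Up to a factor independent of $x$, the series $\Box_\zeta(x,z)$ is the Euler--Maclaurin asymptotics of $\prod_{l\geq1}m(x+lz)/(1-e^{-x}q^l)$. From now on, we take
\begin{equation}\label{eq:theta0}
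\theta_0:=\sum_x\int_0^x\log\frac y{1-e^{-y}}\,dy\in H^{\geq4}.
\end{equation}
Since $g_\zeta(x,0)=(1-e^{-mx})/(mx)$, formula (\ref{eq:EM}) gives
\begin{equation}\label{eq:R}
\Box_\zeta(z)=R_\zeta(z)\exp\Big(-\frac{\Psi^m\theta_0}{mz}\Big),\qquad\log R_\zeta\in H^{\geq2}[[z]].
\end{equation}

\subsection{The theorem of Givental and Tonita}
Let $\cH_+:=H[[z]][[t,Q]]$. The Lagrangian cone $\mathcal{L}$ of cohomological Gromov--Witten theory is the union of the spaces $zY(\theta)\cH_+$. Its tangent space along $zY(\theta)\cH_+$ is $Y(\theta)\cH_+$ \cite{Gi2}. By Coates--Givental \cite{CG2}, the cone of fake quantum $K$-theory is $\Box_1\mathcal{L}$.

Givental and Tonita prove that $\cJ(\bt)_1$ lies on $\Box_1\mathcal{L}$. For $m\geq2$, they obtain a space containing $\cJ(\bt)_\zeta$ from the tangent space at $\cJ(0)_1$. One applies the $m$-th Adams operation, extended by $z\mapsto mz$ and $Q\mapsto Q^m$, and then multiplies by $\Box_\zeta/\Psi^m(\Box_1)$. See also \cite{To} and \cite[\S4]{RZ} for this formulation. Using (\ref{eq:R}), we can state their result as follows.

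\begin{theorem}[\cite{GT}]\label{thm:GT}
The coefficients of $\cJ(\bt)-(1-q+\bt)$ are rational functions of $q$ which vanish at $\infty$ and have poles only at roots of unity. There is a series $\sigma(t,Q)\in H[[t,Q]]$ with $\sigma(0,0)=0$ such that
\begin{enumerate}
\item $\cJ(\bt)_1\in R_1(z)\,\widehat Y\big(\sigma(t,Q),Q,z\big)\,z\cH_+$;
\item $\cJ(\bt)_\zeta\in R_\zeta(z)\,\Psi^m\,\widehat Y\big(\sigma(0,Q^m),Q^m,mz\big)\,\cH_+$ for every $\zeta$ of order $m\geq2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Our $z$ has the opposite sign to that of the references. Also, the loop spaces of twisted theories are often identified by multiplying by square roots of the twisting classes, and these square roots then appear in the operators $\Box_\zeta$. We do not rescale in this way.

One can check the normalization on $\PP^{N-1}$, where $\cJ(0)=(1-q)\sum_dQ^d\prod_{l=1}^d(1-e^{-x}q^l)^{-N}$ with $x$ the hyperplane class. Definition \ref{def:box} gives
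\[
\prod_{l=1}^{mk}(1-e^{-x}q^l)^{-N}=\frac{\Box_\zeta(x,z)^N}{\Box_\zeta(x+kz,z)^N}\prod_{l=1}^k(mx+lmz)^{-N}.
\]
Functions of $x+kz$ act on the cohomological $J$-function as differential operators in $Q$. The factor which remains is exactly $\Box_\zeta(x,z)^N$.
\end{remark}

\begin{corollary}\label{cor:S}
Let $\theta(Q):=\theta_0+\sigma(0,Q)$. For every root of unity $\zeta$, including $\zeta=1$, there is an invertible $V_\zeta\in\mathrm{End}(H)[[z]][[Q]]$ such that
\[
S_\zeta=\Box_\zeta(z)\,\Psi^m\,Y\big(\theta(Q^m),Q^m,mz\big)\,V_\zeta.
\]
\end{corollary}
\begin{proof}
The vector $S\phi$ is the derivative of $\cJ(\bt)$ at $t=0$ in the direction $\phi$. Differentiate the two conditions of Theorem \ref{thm:GT}, using (\ref{eq:qde}) for the first one. This gives the factorization. The series $V_\zeta$ is invertible because it equals $\Psi^{1/m}R_\zeta^{-1}$ at $Q=0$.
\end{proof}

\section{Convergence of the $J$-function}\label{sec:conv}
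In this section, we first introduce norms on Laurent series at each root of unity. Then we turn Theorem \ref{thm:GT} into an inequality for one majorant series, and we deduce Theorem \ref{thmA}.

\subsection{Norms at roots of unity}
The series $R_\zeta$ diverge, so we use norms of Gevrey type. Let $F=\sum F_jz^j$ be a formal Laurent series, with polar part $[F]_-$ and regular part $[F]_+$. For $a\geq1$, let $\|F\|_a\in[0,\infty]$ be the smallest $K$ such that
\[
\|F_j\|\leq Ka^jj!\quad\text{and}\quad\|F_{-j}\|\leq\frac K{a^jj!}\qquad\text{for all }j\geq0.
\]
The inequalities $i!\,j!\leq(i+j)!\leq2^{i+j}i!\,j!$ imply that, for a power series $R$,
\begin{equation}\label{eq:prod}
\|RF\|_a\leq3\,\|R\|_{a/4}\,\|F\|_a.
\end{equation}

\begin{lemma}\label{lem:R}
There is a constant $a_0\geq4$ such that $\|R_\zeta^{\pm1}\|_{a_0m^2/4}\leq Cm^C$ for all $\zeta$.
\end{lemma}
\begin{proof}
We have
\[
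g_\zeta=\frac{1-e^{-x-z}}{x+z}\prod_{l=1}^{m-1}\frac{1-\zeta^le^{-x-lz/m}}{1-\zeta^l},
\]
and $|1-\zeta^l|\geq4/m$ in each factor. Hence $\log g_\zeta$ is holomorphic and bounded by $1$ for $|x|,|z|\leq1/(Cm^2)$. By Cauchy's estimate and (\ref{eq:EM}), the coefficient of $x^kz^j$ in $\log\Box_\zeta(x,z)$, for $j\geq0$, is at most $(j+2)\,j!\,(Cm^2)^{k+j}$ in absolute value. Only $k\leq\dim X$ contributes to $\log R_\zeta$, so $\|\log R_\zeta\|_{Cm^2}\leq Cm^C$. Since $(\log R_\zeta)^{\dim X+1}=0$, the lemma follows from (\ref{eq:prod}).
\end{proof}

We fix $a_0$ and abbreviate $\|\cdot\|_{a_0m^2}$ to $\|\cdot\|_{(m)}$. The next lemma controls the interaction between different poles.

\begin{lemma}\label{lem:pf}
Let $F$ be a rational function which vanishes at $\infty$ and has its only pole at $\zeta$. Put $K=\|[F_\zeta]_-\|_{(m)}$.
\begin{enumerate}
\item We have $\|F(q)\|\leq K\exp\big(1/(m^3\rho)\big)$, where $\rho=\min(1,|q-\zeta|)$.
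\item For every root of unity $\eta$ of order $l$, we have $\|F_\eta\|_{(l)}\leq e^{l+m}K$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the residue theorem,
\[
F(q)=\frac1{2\pi i}\oint_{|q'-\zeta|=\rho/2}[F_\zeta]_-(z(q'))\,\frac{dq'}{q-q'}.
\]
On the contour, $|z|\geq m\rho/4$ and $\|[F_\zeta]_-(z)\|\leq K\exp(1/(a_0m^2|z|))$. This proves (1).

If $\eta\neq\zeta$, then $|\eta-\zeta|\geq4/(lm)$. For $q=\eta e^{-z/l}$ with $|z|\leq1/m$, we get $\rho\geq1/(lm)$, so $\|F(q)\|\leq e^lK$. The $j$-th Taylor coefficient is therefore bounded by $e^lm^jK\leq e^{l+m}j!\,K$. If $\eta=\zeta$, then $\rho\geq1/(2m)$ on the circle $|z|=1$. So the coefficients of $[F_\zeta]_+$ are bounded by $e^2K$.
\end{proof}

Let $\widehat Y^{(m)}:=\Psi^m\,\widehat Y(\sigma,Q,mz)\,\Psi^{1/m}$. For a power series $u$ in $z$, define
\[
\cP^{(m)}u:=\Big[\widehat Y^{(m)}\big[(\widehat Y^{(m)})^{-1}u\big]_+\Big]_-.
\]
If $F=\widehat Y^{(m)}v$ with $v$ regular, then $v=[(\widehat Y^{(m)})^{-1}[F]_+]_+$, and hence
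\begin{equation}\label{eq:graph}
[F]_-=\cP^{(m)}[F]_+.
\end{equation}
Let $\cP_n^{(m)}$ be the part of $\cP^{(m)}$ of degree $n$ in $(\sigma,Q)$. Note that $\cP^{(m)}_0=0$.

\begin{lemma}\label{lem:P}
We have $\|\cP_n^{(m)}u\|_{(m)}\leq(Cm^C)^n\|u\|_{(m)}$ for $n\geq1$.
\end{lemma}
\begin{proof}
Conjugation by $\Psi^m$ costs at most a factor $m^{\dim X}$, and the substitution $z\mapsto mz$ only decreases the coefficients. Apart from these, the coefficient of $z^{-k}$ in $\cP_n^{(m)}u$ is the sum of the terms $Y^+_{n_1,k+i}Y^-_{n_2,j}u_{i+j}$ with $n_1+n_2=n$. Put $a=a_0m^2$. By Lemma \ref{lem:Y}, such a term vanishes unless $k+i+j\leq\nu n$, and its norm is at most
\[
\frac{C^na^{i+j}(i+j)!}{(k+i)!\,j!}\|u\|_{(m)}\leq\frac{C^n(2a)^{\nu n}}{a^kk!}\|u\|_{(m)}.
\]
The number of terms is polynomial in $n$.
\end{proof}

\subsection{The proof of Theorem \ref{thmA}}
We prove the following more precise statement, which will also be used in Section \ref{sec:mod}.

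\begin{proposition}\label{prop:bound}
Let $F(q)$ be the coefficient of a monomial of degree $n$ in $(t,Q)$ in the series $\cJ(\bt)-(1-q+\bt)$. Then the poles of $F$ are roots of unity of order at most $n$, and
\begin{equation}\label{eq:bound}
\|F(q)\|\leq C^n\max_{\zeta:\ m\leq n}\exp\Big(\frac1{m^3|q-\zeta|}\Big).
\end{equation}
The same holds for the coefficients of $Q^\beta$ in $S$ and in $S^{-1}$, with $n=|\beta|+1$.
\end{proposition}
\begin{proof}
We extend our norms to power series in $(t,Q)$. To do so, we replace each coefficient by its norm and each monomial of degree $n$ by $y^n$. The result is a series in $y$, and $\ll$ denotes coefficientwise inequality. Write $\cJ=\cJ(\bt)$, and define
\[
E_m:=e^m\sum_{\zeta\text{ of order }m}\big\|[\cJ_\zeta]_-\big\|_{(m)},\qquad E:=\sum_{m\geq1}E_m,\qquad W:=y+\|\sigma\|+E.
\]
Each coefficient of $\cJ$ has finitely many poles. So $W$ has finite coefficients, and $W(0)=0$. We will show that $W$ converges.

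Write $R_\zeta^{-1}\cJ_\zeta=u_\zeta+v_\zeta$, where $u_\zeta=R_\zeta^{-1}(1-q)$. The partial fraction decomposition of $\cJ$, together with (\ref{eq:prod}) and Lemmas \ref{lem:R} and \ref{lem:pf}, gives
\begin{equation}\label{eq:uv}
\|u_\zeta\|_{(m)}\leq C^m,\qquad\|v_\zeta\|_{(m)}\ll C^m(y+E).
\end{equation}
By Theorem \ref{thm:GT} and (\ref{eq:graph}), we have
\[
[\cJ_\zeta]_-=\big[R_\zeta\,\cP^{(m)}[u_\zeta+v_\zeta]_+\big]_-.
\]

For $m\geq2$, the operator $\cP^{(m)}$ is evaluated at $(\sigma(0,Q^m),Q^m)$. These coordinates are majorized by $W(y^m)$. By Lemma \ref{lem:P},
\begin{equation}\label{eq:Em}
E_m\ll(1+W)\sum_{n\geq1}\big(C^mW(y^m)\big)^n.
\end{equation}

For $m=1$, the operator is evaluated at $(\sigma(t,Q),Q)$. The linear part of $\widehat Y$ is $\sigma/z$ plus terms linear in $Q$. Since $u_1$ is divisible by $z$, the term $\cP_1^{(1)}u_1$ does not involve $\sigma$. All other terms are at least quadratic, so
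\begin{equation}\label{eq:E1}
E_1\ll Cy+\sum_{n\geq2}(CW)^n.
\end{equation}

It remains to bound $\sigma$. By Theorem \ref{thm:GT}(1), the coefficient of $z^0$ in $\widehat Y^{-1}(u_1+v_1)$ vanishes. This coefficient is the sum of $-\sigma R_1(0)^{-1}$, the constant term of $v_1$, terms linear in $Q$, and terms which are at least quadratic. By Lemma \ref{lem:Y} and (\ref{eq:uv}),
\begin{equation}\label{eq:sigma}
\|\sigma\|\ll C(y+E)+\sum_{n\geq2}(CW)^n.
\end{equation}

Substituting (\ref{eq:Em}) and (\ref{eq:E1}) into (\ref{eq:sigma}) and adding, we find a constant $C_0$ with
\[
W\ll C_0y+\sum_{n\geq2}(C_0W)^n+(1+W)\sum_{m\geq2}\sum_{n\geq1}\big(C_0^mW(y^m)\big)^n.
\]
The coefficient of $y^{k+1}$ on the right depends only on the truncation $W_k$ of $W$ at degree $k$. Suppose that $W_k(y)\leq2C_0y$ on an interval $[0,y_0]$. If $y_0$ is small in terms of $C_0$, the inequality gives
\[
W_{k+1}(y)\leq C_0y+Cy^2\leq2C_0y
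\]
on the same interval, with $C$ and $y_0$ independent of $k$. By induction, $W(y_0)<\infty$.

Thus the coefficient of $y^n$ in $E$ is at most $C^n$. By (\ref{eq:Em}), the series $E_m$ is divisible by $y^m$. The assertions about $F$ now follow by applying Lemma \ref{lem:pf}(1) to its partial fractions.

The coefficients of $S-1$ are among those of $\cJ$. For $S^{-1}$, we use the unitarity relation \cite{Gi1,IMT}
\[
\chi\big(S(q^{-1})u\otimes S(q)v\big)=\chi(u\otimes v)+\sum_{\beta\neq0}Q^\beta\langle u,v\rangle^K_{0,2,\beta}.
\]
The right side is independent of $q$. It converges, being the value of $\chi(S(q)u\otimes v)$ at $q=0$, and it is nondegenerate at $Q=0$. So the bound for $S^{-1}$ follows from the bound for $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
On $\mathcal{A}_\delta$, the right side of (\ref{eq:bound}) is at most $C^ne^{1/\delta}$. This gives uniform convergence on a polydisc which does not depend on $\delta$. The invariants with first insertion $\phi_aL^k$ are read off from the Taylor expansion of $\cJ-(1-q+\bt)$ at $q=0$ if $k\geq0$, and at $q=\infty$ if $k<0$. Cauchy's estimate gives the stated bound. Hence the genus-zero potential converges. So do the quantum metric and the quantum product, which are defined by its second and third derivatives.
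\end{proof}

\section{Quantum modularity}\label{sec:mod}
In this section, we prove Theorem \ref{thmB}. We first treat the transformation $\tau\mapsto-1/\tau$, and we write $\Omega$ for the corresponding cocycle. We put
\[
q=e^{2\pi i\tau},\qquad\tilde q=e^{-2\pi i/\tau},\qquad Q=e^s,\qquad\tilde Q=e^{s/\tau}.
\]

\subsection{The classical factor}
For $\operatorname{Im}\tau>0$, let
\[
\varphi(x,\tau):=\prod_{l\geq1}\frac{1-e^{-x}q^l}{1-e^{-x/\tau}\tilde q^{\,l}}.
\]
This is Faddeev's quantum dilogarithm. It extends to a meromorphic function on $\C\times\C'$, where $\C'=\C\setminus(-\infty,0]$, and it is holomorphic and nonzero near $\{0\}\times\C'$ \cite{Fa,FKV}. Define
\[
M(\tau):=\prod_x\frac{\varphi(x,\tau)}{\varphi(0,\tau)}\in H,\qquad\tau\in\C',
\]
where $x$ runs over the Chern roots of $T_X$. In the upper half-plane, $M=\Psi^{1/\tau}(\Gamma(\tilde q))/\Gamma(q)$. Therefore
\begin{equation}\label{eq:Omega}
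\Omega(s,\tau)=S(\tilde q,\tilde Q)^{-1}\,\Psi^\tau\,M(\tau)\,e^{-s/(2\pi i\tau)}\,S(q,Q).
\end{equation}
By Proposition \ref{prop:bound}, this formula defines $\Omega$ in both half-planes when $Q$ and $\tilde Q$ are small.

Let $k/m$ be a positive fraction in lowest terms. At $\tau=k/m$, the values $\zeta$ and $\tilde\zeta$ of $q$ and $\tilde q$ have orders $m$ and $k$. The local coordinates at $\zeta$ and $\tilde\zeta$ are
\[
z=2\pi i(k-m\tau)\qquad\text{and}\qquad\tilde z=z/\tau.
\]
We regard $\tau$ as a power series in $z$, and we set
\begin{equation}\label{eq:mu}
\mu:=\frac k\tau=m+\frac z{2\pi i\tau},\qquad\widetilde\Box(z):=\prod_x\Box_{\tilde\zeta}(x/\tau,z/\tau).
\end{equation}

\begin{lemma}\label{lem:M}
The Taylor series of $M$ at $\tau=k/m$ is $\widetilde\Box(z)\,\Box_\zeta(z)^{-1}(\mu/m)^{c_1/z}$.
\end{lemma}
\begin{proof}
We work with one Chern root $x$. The shift $x\mapsto x+z$ multiplies $e^{-x}$ by $q^m$ and $e^{-x/\tau}$ by $\tilde q^k$. Hence
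\[
\frac{\varphi(x+z,\tau)}{\varphi(x,\tau)}=\frac{\prod_{l=1}^k(1-e^{-x/\tau}\tilde q^{\,l})}{\prod_{l=1}^m(1-e^{-x}q^l)}=\frac{g_{\tilde\zeta}(x/\tau,z/\tau)}{g_\zeta(x,z)}\cdot\frac\mu m.
\]
The series $\Box_{\tilde\zeta}(x/\tau,z/\tau)\,\Box_\zeta(x,z)^{-1}(\mu/m)^{x/z}$ satisfies the same difference equation. Both this series and $\varphi(x,\tau)/\varphi(0,\tau)$ lie in $\exp(z^{-1}x\,\C[[x,z]])$. They are equal by the uniqueness in (\ref{eq:EM}).
\end{proof}

\subsection{Cancellation of poles}
Fix $s$. Expanding both factors $S$ in (\ref{eq:Omega}), we write $\Omega=\sum_{\beta,\tilde\beta}\Omega_{\beta,\tilde\beta}$, where the term $\Omega_{\beta,\tilde\beta}$ includes the monomial $Q^\beta\tilde Q^{\tilde\beta}$. Each term is a meromorphic function of $\tau\in\C'$, with poles only at positive rational numbers.

\begin{proposition}\label{prop:cancel}
For every integer $n\geq0$, the finite sum
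\[
\sum_{k|\beta|+m|\tilde\beta|=n}\Omega_{\beta,\tilde\beta}
\]
is regular at $\tau=k/m$. The same holds for the expansion of $\Omega^{-1}$.
\end{proposition}
\begin{proof}
Introduce a formal variable $y$, and substitute $Q=y^ke^s$ and $\tilde Q=y^me^{s/\tau}$ in (\ref{eq:Omega}). We must show that the Laurent expansion of the result lies in the group $\mathbb{G}$ of invertible elements of $\mathrm{End}(H)[[z]][[y]]$.

For $\lambda$ near $m$, let
\[
Q_\lambda:=y^{km}e^{\lambda s},\qquad\theta_\lambda:=\lambda^{-1}\Psi^\lambda\theta(Q_\lambda),\qquad\ell(\lambda):=\lambda s-c_1\log\lambda,
\]
and define
\[
Z(\lambda):=e^{\ell(\lambda)/z}\,Y(\theta_\lambda,\lambda^{-c_1}Q_\lambda,z).
\]
The coefficient of each power of $y$ in $Z(\lambda)$ is polynomial in $1/z$ and holomorphic in $\lambda$. We have $Q^m=Q_m$ and $\tilde Q^k=Q_\mu$, and also $k\tilde z=\mu z$. So Corollary \ref{cor:S} and the homogeneity (\ref{eq:homog}) give
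\begin{align*}
S(q,Q)&\in\Box_\zeta(z)\,e^{-\ell(m)/z}\,Z(m)\,\mathbb{G},\\
\Psi^{1/\tau}S(\tilde q,\tilde Q)&\in\widetilde\Box(z)\,e^{-\ell(\mu)/z}\,Z(\mu)\,\mathbb{G}.
\end{align*}
By (\ref{eq:mu}) and Lemma \ref{lem:M}, the classical factors in (\ref{eq:Omega}) cancel:
\[
e^{\ell(\mu)/z}\,\widetilde\Box(z)^{-1}\,M(\tau)\,e^{-s/(2\pi i\tau)}\,\Box_\zeta(z)\,e^{-\ell(m)/z}=1.
\]
Hence $\Omega\in\mathbb{G}\,Z(\mu)^{-1}Z(m)\,\mathbb{G}$.

It remains to compare $Z(\mu)$ with $Z(m)$. By (\ref{eq:qde}),
\[
z\partial_\lambda Z=Z\circ\big((\partial_\lambda\theta_\lambda+\ell'(\lambda))*\big).
\]
By induction, $Z^{-1}(z\partial_\lambda)^jZ$ is regular in $z$ for every $j$. Since $\mu-m=z/(2\pi i\tau)$, Taylor's formula reads
\[
Z(m)^{-1}Z(\mu)=\sum_{j\geq0}\frac1{j!\,(2\pi i\tau)^j}\,\big(Z^{-1}(z\partial_\lambda)^jZ\big)\Big|_{\lambda=m}.
\]
The sum converges $z$-adically in each coefficient of $y$, so it is regular in $z$. Its value at $y=0$ is the exponential of an element of $H^{\geq2}[[z]]$, which is invertible. Thus $Z(m)^{-1}Z(\mu)\in\mathbb{G}$.
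\end{proof}

\subsection{The proof of Theorem \ref{thmB}}
We begin with $\Omega$. Fix $\tau_0>0$ and let $\Delta$ be the disc $|\tau-\tau_0|\leq\tau_0/2$. We write $n=1+|\beta|+|\tilde\beta|$.

First we bound the residues. By Proposition \ref{prop:bound}, a pole $k/m\in\Delta$ of $\Omega_{\beta,\tilde\beta}$ satisfies $m\leq n$ or $k\leq n$. Since $k$ and $m$ are comparable, we have $m\leq C_1n$, with $C_1$ depending on $\tau_0$. Draw the circle of radius $1/(2C_1mn)$ around $k/m$. Distinct fractions with denominators $m$ and $m'$ differ by at least $1/(mm')$. So the circle encloses no other pole, and its distance from every fraction $k'/m'$ with $m'\leq C_1n$ is at least $1/(2C_1m'n)$. On this circle, the exponents in (\ref{eq:bound}) for $q$ and for $\tilde q$ are therefore at most $Cn$.

It follows that there is a constant $C_2$, depending only on $X$ and $\tau_0$, with the following property. If such a circle lies in $\Delta$, and if $|Q_j|,|\tilde Q_j|\leq\rho$ on it, then on the circle
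\begin{equation}\label{eq:res}
\|\Omega_{\beta,\tilde\beta}\|\leq C_{s,\rho}\,(C_2\rho)^n.
\end{equation}
Choose $\rho<1/C_2$, and so small that the polydisc of radius $2\rho$ lies in the domain of convergence of $S^{\pm1}$ given by Proposition \ref{prop:bound}. Choose $T$ such that $e^{-T}<\rho$ and $e^{-T/\tau_0}<\rho$.

Let $s^0$ satisfy $\operatorname{Re}s^0_j<-T$. Take a small rectangle $\Pi$ around $\tau_0$, inside the interior of $\Delta$, whose vertical sides cross the real axis at quadratic irrationals. We may assume that $|Q_j|,|\tilde Q_j|\leq\rho$ for $s$ near $s^0$ and $\tau$ in a neighborhood of $\Pi$. Quadratic irrationals are badly approximable. Hence there is a $\delta>0$ such that $q,\tilde q\in\mathcal{A}_\delta$ for all $\tau\in\partial\Pi$. The series $\sum\Omega_{\beta,\tilde\beta}$ thus converges uniformly on $\partial\Pi$, and
\[
\widehat\Omega(s,\tau):=\frac1{2\pi i}\oint_{\partial\Pi}\Omega(s,\tau')\,\frac{d\tau'}{\tau'-\tau}
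\]
is holomorphic for $s$ near $s^0$ and $\tau$ in the interior of $\Pi$. For non-real $\tau$, termwise integration gives
\[
\widehat\Omega(s,\tau)=\Omega(s,\tau)+\sum_{\beta,\tilde\beta}\ \sum_{k/m\in\Pi}\operatorname*{Res}_{\tau'=k/m}\frac{\Omega_{\beta,\tilde\beta}(s,\tau')}{\tau'-\tau}\,d\tau'.
\]
Each inner sum has at most $Cn^2$ nonzero terms. For large $n$, the circles above lie in the chosen neighborhood of $\Pi$ and stay away from $\tau$. By (\ref{eq:res}), the double sum converges absolutely. We may therefore sum first over the pairs $(\beta,\tilde\beta)$ with $k/m$ and $k|\beta|+m|\tilde\beta|$ fixed. Each of these sums vanishes by Proposition \ref{prop:cancel}.

So $\widehat\Omega$ is a holomorphic extension of $\Omega$, and it agrees with (\ref{eq:Omega}) in both half-planes. The same argument applies to $\Omega^{-1}$, so the extension is invertible. This proves the theorem for $\gamma_0=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

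For general $\gamma$, a direct computation from (\ref{eq:cocycle}) gives the cocycle relation
\begin{equation}\label{eq:cocrel}
\Omega_{\gamma'\gamma}(s,\tau)=\Omega_{\gamma'}\Big(\frac s{c\tau+d},\gamma\tau\Big)\,\Omega_\gamma(s,\tau).
\end{equation}
If $c=0$, then $d=1$ and $\Omega_\gamma=1$. If $c>0$, let $l=\lceil d/c\rceil$ and write
\[
\gamma=\gamma'\gamma_0\begin{pmatrix}1&l\\0&1\end{pmatrix}.
\]
The bottom row of $\gamma'$ is $(cl-d,c)$, and $0\leq cl-d<c$. The automorphy factors of $\gamma_0$ and $\gamma'$ at the relevant images of $\tau_0$ are $\tau_0+l$ and $(c\tau_0+d)/(\tau_0+l)$. Both are positive. So the theorem follows from (\ref{eq:cocrel}) by induction on $c$. If $c<0$, we apply the case just proved to $\gamma^{-1}$ at the point $\gamma\tau_0$, and use (\ref{eq:cocrel}) once more. This completes the proof of Theorem \ref{thmB}.\qed

\begin{remark}
The shift $s\mapsto s+2\pi i\tau p_j$ multiplies $Q_j$ by $q$ and fixes $\tilde Q$. By (\ref{eq:Omega}), it multiplies $\Omega$ on the right by $S^{-1}e^{-p_j}(q^{Q_j\partial_{Q_j}}S)$. This is the matrix of the $q$-difference connection of quantum $K$-theory \cite{GT,IMT}. Thus $\Omega$ is a fundamental solution of that connection which, unlike $S$, stays holomorphic when $q$ crosses the unit circle.
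\end{remark}

\end{document}
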